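\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{On the almost everywhere regularity of solutions\\ of nonlocal elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of uniformly elliptic second order equations satisfy Lin's $W^{2,\eps}$ estimate, however rough the coefficients are. We show that the analogous $W^{\sigma,\eps}$ estimate is false for the integro-differential equations of order $\sigma\in(0,2)$ of Caffarelli and Silvestre, in every dimension and for every ellipticity ratio larger than one. There are solutions whose pointwise H\"older exponent is smaller than $\sigma$ almost everywhere, and this exponent is arbitrarily small if the ratio is large. On the other hand, we prove a $W^{s,\eps}$ estimate for the whole class with $s=\sigma-K(2-\sigma)$, and a loss of order $2-\sigma$ is optimal. We also give an explicit translation invariant Isaacs operator and a solution with continuous right-hand side whose fractional Laplacian diverges almost everywhere.
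\end{abstract}

\section{Introduction}

Two regularity results are available for second order elliptic equations in non-divergence form with measurable coefficients. The Krylov--Safonov theorem says that solutions are H\"older continuous at every point, with an exponent which depends on the ellipticity. The theorem of Lin \cite{lin}, see also Evans \cite{evans} and \cite[Chapter 7]{cc}, says that at almost every point they have the full smoothness of order two, and that the second derivatives lie in $L^\eps$ for some $\eps>0$. In the same spirit, viscosity solutions are twice differentiable almost everywhere \cite{trudinger}. Lin's estimate underlies the $W^{2,p}$ theory \cite{caffarelli} and the partial regularity theory \cite{ass} of fully nonlinear equations.

The nonlocal counterparts of these equations are built from the operators
\begin{equation}\label{eq:L}
Lu(x)=(2-\sigma)\int_{\R^d}\big(u(x+y)+u(x-y)-2u(x)\big)\frac{a(x,y)}{|y|^{d+\sigma}}\,dy,
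\qquad \lambda\le a(x,y)\le\Lambda,
\end{equation}
which arise as generators of stable-like jump processes. The Krylov--Safonov theorem was extended to this class by Bass and Levin \cite{bl} and, for nonlinear equations and uniformly as $\sigma\to2$, by Caffarelli and Silvestre \cite{cs}.

Less is known about Lin's theorem. The closest result is due to Yu \cite{yu}, who bounded the derivatives of order $\sigma$ in $L^\eps$ for coefficients of the special form $a(x,y)=y\cdot B(x)y/|y|^2$; see Kitano \cite{kitano} for $W^{\sigma,p}$ estimates in this setting. Yu's proof uses the Aleksandrov--Bakelman--Pucci estimate of Guillen and Schwab \cite{gs}, which relies on this form of the coefficient. For linear equations in which $a$ does not depend on $x$ there is a full $L^p$ theory \cite{dk}. To our knowledge, it has remained open whether Lin's estimate holds for the class \eqref{eq:L} itself, that is, whether
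\begin{equation}\label{eq:question}
\big\|(-\Delta)^{\sigma/2}u\big\|_{L^\eps(B_{1/2})}\le C\big(\|u\|_\infty+\|Lu\|_{L^\infty(B_1)}\big)
\end{equation}
for smooth $u$, with $\eps$ and $C$ depending only on $d,\sigma,\lambda,\Lambda$.

We show that \eqref{eq:question} fails whenever $\lambda<\Lambda$, and we determine the order of magnitude of the smoothness which is lost. In the first part of the paper, Section~\ref{s:rough}, we construct solutions which lose at least $c(2-\sigma)$ derivatives at almost every point, cf.\ Theorem~\ref{t:loss}. The mechanism is the following. The coefficient in \eqref{eq:L} can be chosen independently on each scale of $|y|$. Oscillations of both signs on coarse scales therefore leave room in the equation for larger oscillations on finer scales, and at a typical point this room grows exponentially with the number of scales.

In the second part, Section~\ref{s:estimate}, we prove that no more than $K(2-\sigma)$ derivatives can be lost, cf.\ Theorem~\ref{t:estimate}. Finally, in Section~\ref{s:isaacs}, we show that pointwise regularity of order $\sigma$ can fail almost everywhere even for an operator which does not depend on $x$, cf.\ Theorem~\ref{t:isaacs}.

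\section{Basic definitions and notation}

We write $B_r(x)$ for the open ball in $\R^d$, $B_r=B_r(0)$, $|E|$ for Lebesgue measure and $\T=\R/\Z$. Periodic functions have period one. Throughout, $d\ge1$, $\sigma\in(0,2)$, $0<\lambda<\Lambda$, and
\[
\theta:=\frac{\Lambda-\lambda}{\Lambda+\lambda},\qquad
\kappa(dy):=\frac{(2-\sigma)\,dy}{|y|^{d+\sigma}},\qquad
\delta u(x,y):=u(x+y)+u(x-y)-2u(x).
\]

\medskip\noindent\textbf{Pointwise smoothness:} We set
\[
\Theta_su(x):=\sup_{0<|y|\le1}\frac{|\delta u(x,y)|}{|y|^s}.
\]
If $u$ is bounded and differs from an affine function by $O(|z-x|^s)$ as $z\to x$, then $\Theta_su(x)<\infty$.

\medskip\noindent\textbf{Operators:} For $u\in C_b^2(\R^d)$ let
\[
A^\pm u(x):=\int(\delta u(x,y))^\pm\,\kappa(dy),\qquad A:=A^+-A^-,\qquad N:=A^++A^-.
\]
Thus $A$ is a positive multiple of $-(-\Delta)^{\sigma/2}$. The extremal operators of the class \eqref{eq:L} are
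\[
\cM^+=\Lambda A^+-\lambda A^-=\tfrac{\Lambda+\lambda}2(A+\theta N),\qquad
\cM^-=\lambda A^+-\Lambda A^-=\tfrac{\Lambda+\lambda}2(A-\theta N).
\]
The image of $\kappa$ under $y\mapsto y_1$ is a multiple of the one-dimensional measure $\kappa$. On functions of $x_1$ alone, all these operators therefore agree with their one-dimensional versions, up to one common positive factor.

\medskip\noindent\textbf{Solutions:} For an open set $\Omega$ and a constant $F\ge0$, we denote by $\cS(F,\Omega)$ the set of all $u\in C_b(\R^d)$ such that
\[
\cM^-u\le F\quad\text{and}\quad\cM^+u\ge-F\qquad\text{in }\Omega
\]
in the viscosity sense of \cite{cs}. This set contains the solutions of linear, Bellman and Isaacs equations formed from \eqref{eq:L} with right-hand side bounded by $F$. A function $u\in C_b^2(\R^d)$ is in $\cS(0,\Omega)$ if, and only if,
\begin{equation}\label{eq:balance}
|Au|\le\theta Nu\qquad\text{in }\Omega.
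\end{equation}
In this case $Lu=0$ holds classically in $\Omega$ for the measurable coefficient
\begin{equation}\label{eq:coefficient}
a(x,y)=\frac{\Lambda+\lambda}2\Big(1-\frac{Au(x)}{Nu(x)}\sgn\delta u(x,y)\Big)\in[\lambda,\Lambda],
\end{equation}
where $0/0:=0$. We need the following results from \cite[Lemma 4.5, Theorem 11.1]{cs}.

\begin{theorem}\label{t:cs}
\begin{enumerate}
\item Let $I$ be an inf-sup of translation invariant operators of the form \eqref{eq:L}. Suppose that $u_n\to u$ in $C_b(\R^d)$, that $f_n\to f$ in $C_b(\Omega)$ and that $Iu_n\le f_n$ in $\Omega$. Then $Iu\le f$ in $\Omega$ in the viscosity sense. The same holds for the reverse inequality.
\item If $\sigma\ge3/2$ and $u\in\cS(F,B_2)$ is non-negative on $\R^d$, then $\sup_{B_{1/2}}u\le C(u(0)+F)$, where $C=C(d,\lambda,\Lambda)$.
\end{enumerate}
\end{theorem}

\section{Main results}

Our first result provides solutions which are rough almost everywhere. Its proof is given in Section~\ref{s:rough}.

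\begin{theorem}[Loss of smoothness]\label{t:loss}
In each of the following two cases there is a function $u\in\cS(0,B_1)$, which is a uniform limit of functions in $\cS(0,B_1)\cap C_b^\infty(\R^d)$, such that for almost all $x\in B_1$
\begin{equation}\label{eq:rough}
\Theta_su(x)=\infty\quad\text{and}\quad
\int_{|y|\le1}\frac{|\delta u(x,y)|^p}{|y|^{d+sp}}\,dy=\infty\quad\text{for all }p>0.
\end{equation}
\begin{enumerate}
\item $\Lambda/\lambda>1$ is arbitrary, $0<\sigma_0\le\sigma<2$ and $s=\sigma-c(2-\sigma)>0$. Here $c>0$ is a suitable constant which depends only on $\Lambda/\lambda$ and $\sigma_0$.
\item $s\in(0,\sigma)$ is arbitrary, and $\Lambda/\lambda$ exceeds a constant which depends only on $s$ and $\sigma$.
\end{enumerate}
\end{theorem}

The construction also rules out \eqref{eq:question}, and indeed any uniform decay of the distribution function.

\begin{corollary}\label{c:weak}
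For all $d$, $\sigma$ and $\lambda<\Lambda$ there is a constant $c>0$ with the following property. For every $t>0$ there are an operator \eqref{eq:L} and a function $u\in C_b^\infty(\R^d)$ such that $\|u\|_\infty\le1$, $Lu=0$ in $B_1$ and
\[
\big|\{x\in B_{1/2}:|(-\Delta)^{\sigma/2}u(x)|>t\}\big|\ge c.
\]
\end{corollary}

Our second result is the form of Lin's estimate which remains true. It is proved in Section~\ref{s:estimate}.

\begin{theorem}[Estimate with loss]\label{t:estimate}
There are constants $\eps,K,C>0$, depending only on $d,\lambda,\Lambda$, such that for all $\sigma\in(0,2)$ and $u\in\cS(F,B_1)$
\[
\|\Theta_su\|_{L^\eps(B_{1/2})}\le C(\|u\|_\infty+F),\qquad s:=\sigma-K(2-\sigma).
\]
\end{theorem}

The statement has content when $s>0$. In that case, for $0<\beta<s$, the integral defining $(-\Delta)^{\beta/2}u$ converges absolutely almost everywhere in $B_{1/2}$ and belongs to $L^\eps(B_{1/2})$. The constants do not depend on $\sigma$, and $s\to2$ as $\sigma\to2$.

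Let $s_*=s_*(d,\sigma,\Lambda/\lambda)$ be the supremum of all $s$ such that $\Theta_su<\infty$ almost everywhere in $B_{1/2}$ for every $u\in\cS(0,B_1)$. For second order equations this number is $2$, whatever the ellipticity. Theorems~\ref{t:loss} and \ref{t:estimate} give at once:

\begin{corollary}\label{c:critical}
There are constants $c,K>0$, depending only on $d$ and $\Lambda/\lambda$, such that
\[
c(2-\sigma)\le\sigma-s_*\le K(2-\sigma)\qquad\text{for all }\sigma\in[1,2).
\]
For fixed $\sigma\in(0,2)$ we have $s_*<\sigma$, and $s_*\to0$ as $\Lambda/\lambda\to\infty$.
\end{corollary}

The coefficients \eqref{eq:coefficient} oscillate in $x$. Our last result concerns an operator which has no such dependence.

\begin{example}\label{e:isaacs}
Let $W_j:=\{y:2^{-(j+1)^2}<|y|\le2^{-j^2}\}$ for $j\ge0$. Put $e(y):=(-1)^j$ on $W_j$ and $e(y):=1$ for $|y|>1$, and define
\[
Iu(x):=\frac{\Lambda+\lambda}2\int\big(\delta u(x,y)+\theta e(y)|\delta u(x,y)|\big)\,\kappa(dy).
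\]
This operator is obtained from \eqref{eq:L} by maximising over the values of $a(y)$ on $\{e=1\}$ and minimising over its values on $\{e=-1\}$. It is thus an Isaacs operator. It is positively homogeneous and invariant under translations and rotations.
\end{example}

We denote by $(e^{tA})_{t\ge0}$ the isotropic stable semigroup generated by $A$.

\begin{theorem}\label{t:isaacs}
Let $I$ be the operator from Example~\ref{e:isaacs}. There are bounded, uniformly continuous functions $u$ and $f$ such that $Iu=f$ in $\R^d$ in the viscosity sense and, for almost all $x$,
\[
\limsup_{r\to0}\Big|\int_{|y|>r}\delta u(x,y)\,\kappa(dy)\Big|
=\limsup_{t\to0}\frac{|e^{tA}u(x)-u(x)|}t=\infty.
\]
\end{theorem}

\begin{remark}
(i) Theorem~\ref{t:isaacs} holds however close $\Lambda/\lambda$ is to one. In contrast, if $u$ and $f$ are bounded and uniformly continuous and $Au=f$ in the sense of distributions, then both the truncated integrals and the difference quotients converge uniformly to $f$, cf.\ \cite[Theorem 1.1]{kwasnicki}.

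(ii) We do not determine the exact value of $s_*$, nor the best exponent $\eps$ in Theorem~\ref{t:estimate}.
\end{remark}

\section{Rough solutions}\label{s:rough}

The solutions in Theorem~\ref{t:loss} will be functions of $x_1$, so we take $d=1$ and work on the interval $[-1,1]$. They are lacunary series whose amplitudes are products of Riesz type. Such products are a classical source of examples for equations with rough coefficients, see e.g.\ \cite{cfk}.

Fix $\gamma\in(0,\sigma)$, $\Gamma\ge1$ and an integer $b\ge\Gamma$ such that $b^{2-\sigma}\ge4$ and $b^{\sigma-\gamma}\ge2$. Let $w$ and $\varphi_j$, $j\ge1$, be smooth periodic functions with
\begin{equation}\label{eq:phi}
-\log2\le\varphi_j\le\gamma\log b-\log2,\qquad|\varphi_j'|\le\Gamma b^j,\qquad|\varphi_j''|\le\Gamma b^{2j}.
\end{equation}
For $k\ge1$ and $1\le n\le\infty$ we set
\begin{equation}\label{eq:series}
a_k:=\exp\Big(\sum_{j=1}^{k-1}\varphi_j\Big),\qquad
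v_k(x):=b^{-\sigma k}a_k(x)w(b^kx),\qquad V_n:=\sum_{k=1}^nv_k.
\end{equation}
Since $a_k\le b^{\gamma k}$, the series converges uniformly. The next lemma allows us to freeze the amplitudes, with errors which are small relative to the value $a_k(x)$ at the point under consideration.

\begin{lemma}\label{l:freeze}
There is an absolute constant $C_0$ such that, with
\[
\omega:=C_0\|w\|_{C^2}\Big(\frac{\Gamma^2b^{-(\sigma-\gamma)/2}}{\sigma-\gamma}+b^{\sigma-2}\Big),
\]
we have for all $x\in\R$ and $1\le k\le n\le\infty$
\begin{align}
\int\big|\delta v_k(x,y)-a_k(x)b^{-\sigma k}\delta w(b^kx,b^ky)\big|\,\kappa(dy)&\le\omega a_k(x),\label{eq:L1}\\
\sup_{|y|\le1}\big|b^{\sigma k}\delta V_n(x,b^{-k}y)-a_k(x)\delta w(b^kx,y)\big|&\le\omega a_k(x).\label{eq:sup}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $\|w\|_{C^2}=1$. Put $q(y):=a_k(x+b^{-k}y)/a_k(x)$. By \eqref{eq:phi}, the first two derivatives of $\log q$ are bounded by $2\Gamma/b\le2$. Hence
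\begin{equation}\label{eq:q}
|q-1|+|q'|+|q''|\le C\Gamma/b\qquad\text{on }[-1,1],
\end{equation}
and $|q(y)-1|\le C\Gamma|y|/b$ for $|y|\le b/\Gamma$.

Now let $|y|>b/\Gamma$. The indices $j<k$ with $\Gamma b^{j-k}|y|\le1$ contribute at most $2$ to $|\log q(y)|$. There are at most $\log(\Gamma|y|)/\log b$ other indices, and each contributes at most $\gamma\log b$. Thus $q(y)\le C(\Gamma|y|)^\gamma$. With $\gamma':=(\sigma+\gamma)/2$, the last two bounds yield
\[
|q(y)-1|\le C\Gamma^2b^{-(\sigma-\gamma)/2}|y|^{\gamma'}\qquad\text{for all }|y|\ge1.
\]
Let $g(y):=(q(y)-1)w(b^kx+y)$. By scaling, the left-hand side of \eqref{eq:L1} equals $a_k(x)\int|\delta g(0,y)|\,\kappa(dy)$. By \eqref{eq:q}, $|\delta g(0,y)|\le C\Gamma b^{-1}y^2$ for $|y|\le1$. Since
\[
\int_{|y|\le1}y^2\,\kappa(dy)=2\quad\text{and}\quad\int_{|y|>1}|y|^{\gamma'}\,\kappa(dy)\le\frac8{\sigma-\gamma},
\]
we obtain \eqref{eq:L1}.

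In \eqref{eq:sup}, the term $v_k$ causes the error $a_k(x)|\delta g(0,y)|\le C\Gamma b^{-1}a_k(x)$. Let $|z-x|\le b^{-k}$. For $j<k$, we use \eqref{eq:q} with $j$ in place of $k$, and $a_j\le2^{k-j}a_k$, to get
\[
b^{(\sigma-2)k}|v_j''(z)|\le C(2b^{\sigma-2})^{k-j}a_k(x).
\]
For $j>k$ we have $a_j(z)\le b^{\gamma(j-k)}a_k(z)\le Cb^{\gamma(j-k)}a_k(x)$, and so
\[
b^{\sigma k}|v_j(z)|\le Cb^{-(\sigma-\gamma)(j-k)}a_k(x).
\]
Summing these geometric series proves \eqref{eq:sup}.
\end{proof}

In both parts of the proof below we take $u_n:=v_0+V_n$ and $u:=u_\infty$, with a suitable $v_0\in C_c^\infty(3,4)$. For $|x|\le1$ we have $\delta v_0(x,y)=v_0(x+|y|)$, which vanishes if $|y|\le2$. By Theorem~\ref{t:cs}(i), $u\in\cS(0,B_1)$ as soon as \eqref{eq:balance} holds on $[-1,1]$ for infinitely many $u_n$.

To obtain \eqref{eq:rough}, we show that for almost all $x\in[-1,1]$ there are infinitely many $k$, and intervals $Y_k\subset[-1,1]$ of a fixed length, such that
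\begin{equation}\label{eq:criterion}
\inf_{y\in Y_k}b^{sk}|\delta u(x,b^{-k}y)|\longrightarrow\infty
\end{equation}
along these $k$. This implies \eqref{eq:rough} in every dimension: restrict the supremum and the integral to those $y\in\R^d$ for which $b^ky_1\in Y_k$ and $|y|\le2b^{-k}$.

\begin{proof}[Proof of Theorem~\ref{t:loss}(i)]
\emph{Step 1: the amplitudes.} Choose an integer $J$ with $2\theta J/\pi-\sqrt{J/2}\ge4$, and define
\[
g(t):=\theta\sum_{j=1}^J|\cos2\pi t_j|-\Big|\sum_{j=1}^J\cos2\pi t_j\Big|,\qquad t\in\T^J.
\]
The Cauchy--Schwarz inequality shows that $\int g\ge4$. Pick a smooth function $\tilde g$ with $g-2\le\tilde g\le g-1$, and put
\[
H:=\|\tilde g\|_\infty^2,\qquad m:=1+\tilde g/H.
\]
As $\int\tilde g\ge2$, we have $1/2\le m\le3/2$. The inequality $\log(1+z)\ge z-z^2$, $|z|\le1/2$, gives $\int\log m\ge1/H$. By Lemma~\ref{l:weyl},
\begin{equation}\label{eq:mean}
\int_0^1\log m(x,bx,\dots,b^{J-1}x)\,dx\ge\frac1{2H}
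\end{equation}
for all large $b$. We set $\varphi_j(x):=\log m(b^{j-J+1}x,\dots,b^jx)$ if $J$ divides $j$, and $\varphi_j:=0$ otherwise. Then \eqref{eq:phi} holds with $\gamma=\sigma/2$ and some $\Gamma$, provided that $b^{\sigma/2}\ge3$. The numbers $J$, $H$ and $\Gamma$ depend only on $\theta$.

\emph{Step 2: the profile and the base.} Let
\[
\mu:=\int2(1-\cos2\pi y)\,\kappa(dy),\qquad
w(t):=-\frac{\cos2\pi t}\mu,\qquad\psi(y):=\frac{2(1-\cos2\pi y)}\mu.
\]
Then $8\le\mu\le C/\sigma_0$, $\delta w(t,y)=\psi(y)\cos2\pi t$, and $\psi\,d\kappa$ is a probability measure. Since $\psi(y)\le C\min\{1,y^2\}$, its mass $\omega'$ outside $\{b^{-1/2}<|y|\le b^{1/2}\}$ satisfies
\[
\omega'\le C\big(b^{-(2-\sigma)/2}+\sigma^{-1}b^{-\sigma/2}\big).
\]
Take $b:=\lceil B^{1/(2-\sigma)}\rceil$. Note that $b\ge\sqrt B$. If $B=B(\theta,\sigma_0)$ is large, then all the previous requirements on $b$ are met, $\log b\le2\log B/(2-\sigma)$, and
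\[
\omega,\ \omega'\le\omega_0:=\min\Big\{\frac1{4J},\frac1{2\mu}\Big\}.
\]

We choose $v_0$ such that $\theta Nv_0-|Av_0|\ge H$ on $[-1,1]$. To see that this is possible, consider $\zeta(x)\sin2\pi lx$, where $0\not\equiv\zeta\in C_c^\infty(3,4)$. As $l\to\infty$, its image under $A$ tends to zero uniformly on $[-1,1]$, while its image under $N$ stays bounded away from zero. A large multiple of such a function will do.

\emph{Step 3: the equation.} Fix $|x|\le1$ and write $a_k=a_k(x)$, $\xi_k:=\cos2\pi b^kx$ and $D_k:=\{b^{-k-1/2}<|y|\le b^{-k+1/2}\}$. By \eqref{eq:L1},
\begin{equation}\label{eq:Av}
|Av_k(x)-a_k\xi_k|\le\omega_0a_k.
\end{equation}
Moreover, $\delta v_k(x,\cdot)$ lies within distance $2\omega_0a_k$, in $L^1(\kappa)$, of the function $a_k\xi_kb^{-\sigma k}\psi(b^k\cdot)\one_{D_k}$. These functions and $\delta v_0(x,\cdot)$ have disjoint supports. Therefore
\[
Nu_n(x)\ge Nv_0(x)+\sum_{k=1}^na_k(|\xi_k|-3\omega_0).
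\]
On the block $iJ<k\le(i+1)J$ the amplitude $a_k$ has a constant value $\alpha_i$. With $t^i:=(b^{iJ+1}x,\dots,b^{(i+1)J}x)$, we have $\alpha_0=1$ and $\alpha_{i+1}=\alpha_im(t^i)$. Since $g-4J\omega_0\ge\tilde g=H(m-1)$, we conclude that
\begin{align*}
\theta Nu_{nJ}(x)-|Au_{nJ}(x)|
&\ge H+\sum_{i=0}^{n-1}\alpha_i\big(g(t^i)-4J\omega_0\big)\\
&\ge H+H\sum_{i=0}^{n-1}(\alpha_{i+1}-\alpha_i)=H\alpha_n>0.
\end{align*}
This is \eqref{eq:balance} for $u_{nJ}$.

\emph{Step 4: roughness.} Multiplication by an integer larger than one is ergodic on $\T$. By \eqref{eq:mean} and Birkhoff's theorem, almost every $x$ satisfies
\begin{equation}\label{eq:growth}
\lim_{k\to\infty}\frac1k\log a_k(x)\ge\frac1{2HJ},
\end{equation}
and $|\xi_k|\ge1/2$ for infinitely many $k$. For these $k$ and $y\in[1/4,3/4]$, \eqref{eq:sup} gives
\[
|\delta u(x,b^{-k}y)|\ge\frac{a_k(x)b^{-\sigma k}}{2\mu}.
\]
Thus \eqref{eq:criterion} holds if $(\sigma-s)\log b\le1/(4HJ)$. We may therefore take
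\[
c:=\min\Big\{\frac1{8HJ\log B},\frac{\sigma_0}2\Big\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:weak}]
We keep the notation of the previous proof. The set of $x\in\T$ where $|\sum_{k=iJ+1}^{(i+1)J}\xi_k|\ge2$ has a measure $q$ which does not depend on $i$. It contains a neighbourhood of $0$, so $q>0$. On this set, \eqref{eq:Av} shows that $|Au_{(i+1)J}-Au_{iJ}|\ge\alpha_i$. By \eqref{eq:growth}, $\alpha_i\to\infty$ almost everywhere.

For every $t$ there is thus some $n$ such that $|Au_{nJ}|>t$ on a subset of $(-1/2,1/2)$ of measure at least $q/3$. The cylinder over this subset meets $B_{1/2}\subset\R^d$ in a set of measure at least $c(q,d)>0$. The functions $u_{nJ}$ are uniformly bounded, and they solve linear equations with the coefficients \eqref{eq:coefficient}. Dividing by $\sup_n\|u_n\|_\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loss}(ii)]
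Choose $\gamma\in(0,\sigma)$ and $\rho\in(0,1/10)$ such that $\gamma(1-9\rho)>\sigma-s$. Let $w\not\equiv0$ be smooth, periodic, odd and supported in $\Z+(-\rho,\rho)$, and put
\[
G:=\{t:\dist(t,\tfrac12\Z)\ge2\rho\}.
\]
If $t\in G\cap[-1/2,1/2]$ and $|z|<\rho$, then $w(t)=w(2t-z)=0$, and so
\begin{equation}\label{eq:spike}
\delta w(t,t-z)=w(z),\qquad\rho\le|t-z|\le1.
\end{equation}
Hence there is some $c_0>0$ such that
\[
\int_{\rho\le|y|\le1}(\delta w(t,y))^\pm\,\kappa(dy)\ge2c_0\qquad\text{for all }t\in G\text{ and both signs}.
\]
Pick a smooth periodic function $\chi$ with $0\le\chi\le\one_G$ and $\int_0^1\chi\ge1-9\rho$, and set
\[
\varphi_j(x):=\gamma\chi(b^jx)\log b-\log2.
\]
Then \eqref{eq:phi} holds with $\Gamma=O(\log b)$, so $\omega\to0$ as $b\to\infty$. We fix $b>1/\rho$ so large that Lemma~\ref{l:freeze} applies and
\[
\omega\,\kappa(\rho\le|y|\le1)\le c_0,\qquad\omega\le\tfrac14\|w\|_\infty,\qquad
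\gamma(1-9\rho)-\frac{\log2}{\log b}>\sigma-s.
\]

For $|x|\le1$ let $S:=\sum_{k\le n}a_k(x)$ and $S_G:=\sum_{k\le n}a_k(x)\one_G(b^kx)$. Summing the inequalities $a_{k+1}\le a_k/2+b^\gamma a_k\one_G(b^kx)$ gives $S\le2+2b^\gamma S_G$. The functions $V_n$ are uniformly bounded. If $v_0$ is a large multiple of a function taking both signs, we therefore have $\int_{|y|>2}(\delta u_n(x,y))^\pm\,\kappa(dy)\ge1$ for all $n$ and $|x|\le1$. Using \eqref{eq:sup} on the disjoint sets $\{\rho b^{-k}\le|y|\le b^{-k}\}$, and then \eqref{eq:L1}, we get
\[
A^\pm u_n(x)\ge1+c_0S_G,\qquad Nu_n(x)\le C(1+S)\le C'(1+c_0S_G),
\]
where $C'$ depends only on $s$ and $\sigma$. Consequently $\cM^-u_n\le0\le\cM^+u_n$ on $[-1,1]$ whenever $\Lambda/\lambda\ge C'$.

By Birkhoff's theorem, for almost every $x$ we have $a_k(x)b^{-(\sigma-s)k}\to\infty$, and $b^kx\in G$ infinitely often. Now \eqref{eq:criterion} follows from \eqref{eq:sup} and \eqref{eq:spike}, with $z$ ranging over an interval on which $w\ge\|w\|_\infty/2$.
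\end{proof}

\section{The estimate with loss}\label{s:estimate}

We will take $K\ge3$. If $\sigma<3/2$, then $s<0$ and $\Theta_su\le4\|u\|_\infty$. We therefore assume that $\sigma\ge3/2$. In this section all constants depend only on $d,\lambda,\Lambda$. Put
\[
h:=2^{-\lceil1/(2-\sigma)\rceil},\qquad\text{so that}\qquad\tfrac14\le h^{2-\sigma}\le\tfrac12.
\]
On scales $\rho\in[h,1]$ we have $\rho^\sigma\le4\rho^2$, so the equation behaves there like one of second order. We prove Lin's estimate at resolution $h$ by the method of sliding paraboloids of Cabr\'e \cite{cabre} and Savin \cite{savin}. We then iterate, losing a constant factor in each step.

Let $Q_0:=[0,1)^d$ and $R:=10\sqrt d$. A \emph{cell} is a dyadic subcube of $Q_0$ with side $h$. In the next two lemmas we assume that
\begin{equation}\label{eq:normal}
v\in\cS(1,B_R),\qquad\|v\|_\infty\le1.
\end{equation}
For $M\ge1$, let $E_M$ be the set of $z\in Q_0$ for which there is some $p\in\R^d$ with
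\begin{equation}\label{eq:contact}
v(x)\ge P(x):=v(z)+p\cdot(x-z)-M|x-z|^2\qquad\text{for all }x\in\R^d.
\end{equation}
These sets increase with $M$.

\begin{lemma}\label{l:contact}
If $z\in E_M$, then $|p|\le3M$ and
\begin{equation}\label{eq:taylor}
|v(x)-v(z)-p\cdot(x-z)|\le CM|x-z|^\sigma\qquad\text{for }|x-z|\le2\sqrt d.
\end{equation}
In particular $p=\nabla v(z)$. Moreover, $|\nabla v(z)-\nabla v(z')|\le CM|z-z'|^{\sigma-1}$ for $z,z'\in E_M$.
\end{lemma}

\begin{proof}
Taking $x-z=p/|p|$ in \eqref{eq:contact} gives $|p|\le M+2$. Fix $\chi\in C_c^\infty(B_{2R})$ with $0\le\chi\le1$ and $\chi=1$ on $B_R$, and let $\phi:=\chi P-(1-\chi)$. Then $v-\phi\ge0$ on $\R^d$ and $(v-\phi)(z)=0$. We also have $\|\phi\|_{C^2}\le CM$. Hence $N\phi\le CM$ and $v-\phi\in\cS(CM,B_R)$.

For $r\le2\sqrt d$ we have $B_{4r}(z)\subset B_R$. After rescaling, Theorem~\ref{t:cs}(ii) shows that $0\le v-P\le CMr^\sigma$ on $B_r(z)$. This proves \eqref{eq:taylor}. Finally, with $r=|z-z'|$, the tangent planes at $z$ and $z'$ differ by at most $CMr^\sigma$ on $B_r(z)$. This gives the last assertion.
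\end{proof}

\begin{lemma}\label{l:cells}
For a cell $Q$ let $M(Q):=\inf\{M\ge1:E_M\cap Q\ne\emptyset\}$. There are constants $\eps\in(0,1]$ and $C$ such that $\sum_Q|Q|\,M(Q)^\eps\le C$.
\end{lemma}

\begin{proof}
Let $x_0$ be the centre of $Q_0$. The function $v+9|\cdot-x_0|^2$ attains its minimum in $B_{1/2}(x_0)$, so $E_9\ne\emptyset$.

We claim that there are constants $D\ge2$ and $c\in(0,1)$ with the following property. If $Q\subsetneq Q_0$ is a dyadic cube with side $\rho\ge h$ whose parent meets $E_M$, then the cells meeting $E_{DM}$ cover at least the fraction $c$ of $Q$.

Let $P$ be the paraboloid \eqref{eq:contact} at a point of $E_M$ in the parent. Then $v-P\ge0$ everywhere, and by Lemma~\ref{l:contact}
\[
v-P\le CM\rho^\sigma\le4CM\rho^2\qquad\text{on }Q.
\]
For $\xi$ in the cube with side $\rho/2$ concentric with $Q$, let $z_\xi$ be a minimiser over $\R^d$ of
\[
v-P+(D-1)M|\cdot-\xi|^2.
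\]
Comparison with the value at $\xi$ gives $|z_\xi-\xi|^2\le4C\rho^2/(D-1)$. We fix $D$ so large that this is less than $(\rho/4)^2$. Then $z_\xi\in Q\cap E_{DM}$, and the vanishing of the gradient at $z_\xi$ means that
\[
\xi=z_\xi+\frac{\nabla v(z_\xi)-\nabla P(z_\xi)}{2(D-1)M}.
\]
If $z_\xi$ and $z_{\xi'}$ lie in the same cell, Lemma~\ref{l:contact} yields $|\xi-\xi'|\le C(h+h^{\sigma-1})\le5Ch$. The points $\xi$ fill a set of measure $(\rho/2)^d$, so the points $z_\xi$ meet at least $c(\rho/h)^d$ cells. This proves the claim.

Let $G_k$ be the union of the cells which meet $E_{9D^k}$, $k\ge0$. Decompose $Q_0\setminus G_k$ into maximal dyadic cubes. Each of them has side at least $h$, differs from $Q_0$, and has a parent which meets $E_{9D^k}$. The claim gives $|Q_0\setminus G_{k+1}|\le(1-c)|Q_0\setminus G_k|$. It remains to choose $\eps$ with $D^\eps(1-c)<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:estimate}]
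We may assume that $\|u\|_\infty+F\le1$. Fix a power of two $r_0=r_0(d)$ with $r_0\le1/(4R)$. Let $\Omega$ be the union of the dyadic cubes with side $r_0$ which meet $B_{1/2}$. Put $r_j:=r_0h^j$ and
\[
\tau:=\sigma-(2-\sigma)\in[1,\sigma).
\]
For a dyadic cube $Q=x_Q+rQ_0\subset\Omega$ with $r\le r_0$, let $T(Q)$ be the infimum of all $T\ge1$ for which there is an affine function $\ell$ with
\begin{equation}\label{eq:T}
|u(x)-\ell(x)|\le Tr^\sigma\Big(1+\frac{|x-x_Q|}r\Big)^\tau\qquad\text{for all }x\in\R^d.
\end{equation}
Write $T_j(x):=T(Q)$ if $Q\ni x$ has side $r_j$. Clearly $T_0\le r_0^{-2}$.

Fix $Q$, take $T=2T(Q)$ and $\ell$ as in \eqref{eq:T}, and set
\[
U(z):=\frac{(u-\ell)(x_Q+rz)}{Tr^\sigma}.
\]
Then $|U(z)|\le(1+|z|)^\tau$. Affine functions have vanishing second differences, so $\cM^-U\le1$ and $\cM^+U\ge-1$ in $B_R$. Choose $\chi\in C_c(B_{3R})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2R}$. On $B_R$ we have
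\[
N\big((1-\chi)U\big)\le C\int_{|y|\ge R}|y|^\tau\,\kappa(dy)\le C\,\frac{2-\sigma}{\sigma-\tau}=C.
\]
Hence $v:=\chi U/C_1$ satisfies \eqref{eq:normal} for a suitable constant $C_1$.

Let $Q'$ be a cell, $M:=2M(Q')$ and $z\in Q'\cap E_M$, and let $\ell'$ be the tangent plane of $U$ at $z$. Then
\[
|U(x)-\ell'(x)|\le CM|x-z|^\tau\qquad\text{for all }x\in\R^d.
\]
For $|x-z|\le1$ this follows from \eqref{eq:taylor}. For $|x-z|>1$ it follows from the growth of $U$, the bound $|p|\le3M$ and $\tau\ge1$. Since $h^\tau\le4h^\sigma$, the right-hand side is at most $CMh^\sigma(1+|x-x_{Q'}|/h)^\tau$. In the original variables, this says that
\[
T(x_Q+rQ')\le CM(Q')T(Q).
\]
By Lemma~\ref{l:cells}, there is a constant $C_2\ge1$ such that $\int_\Omega T_{j+1}^\eps\le C_2\int_\Omega T_j^\eps$. Thus $\int_\Omega T_j^\eps\le CC_2^j$.

Now let $x\in\Omega$ and $r_j<|y|\le r_{j-1}$ for some $j\ge1$. By \eqref{eq:T}, and since $h^{\sigma-s}\le2^{-K}$,
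\[
|\delta u(x,y)|\le CT_j(x)r_j^\sigma(|y|/r_j)^\tau\le CT_j(x)|y|^\sigma\le C2^{-(j-1)K}T_j(x)|y|^s.
\]
For $r_0<|y|\le1$ we have $|\delta u(x,y)|\le4r_0^{-2}|y|^s$. Altogether,
\[
\int_\Omega(\Theta_su)^\eps\le C+C\sum_{j\ge1}2^{-(j-1)K\eps}C_2^j,
\]
which is bounded if we choose $K\ge3$ with $2^{K\eps}\ge2C_2$.
\end{proof}

\section{Translation invariant equations}\label{s:isaacs}

For Theorem~\ref{t:isaacs} we again add rapidly oscillating terms one at a time. The fractional Laplacians of the partial sums then behave like a martingale. Their images under $I$ behave like the same martingale plus a drift whose sign we can choose, and we use the drift to keep them bounded. The passage from martingales to rapidly increasing frequencies is a well-known transference device, cf.\ Bourgain \cite{bourgain}.

In this section all functions are periodic functions of $x_1$, and $I_0:=\frac2{\Lambda+\lambda}I$.

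\begin{lemma}\label{l:step}
Let $u$ be smooth, let $a\ge0$ be continuous, and let $\eta>0$. For every sufficiently large $j$ there is a smooth function $v$ such that, with $n:=2^{j^2+j}$ and $\xi(x):=\cos2\pi nx_1$,
\[
\|v\|_\infty\le\eta,\qquad\|Av-a\xi\|_\infty\le\eta,\qquad
\big\|I_0(u+v)-I_0u-a\big(\xi+(-1)^j\theta|\xi|\big)\big\|_\infty\le\eta.
\]
\end{lemma}

\begin{proof}
By uniform approximation we may assume that $a$ is smooth. Let $\psi(y):=2(1-\cos2\pi y_1)/\mu$, with $\mu$ chosen such that $\int_{\R^d}\psi\,d\kappa=1$. Put $\psi_n(y):=n^{-\sigma}\psi(ny)$ and $v:=-n^{-\sigma}a\xi/\mu$. As in the proof of Lemma~\ref{l:freeze},
\[
n^\sigma\big|\delta v(x,y/n)-a(x)\xi(x)\psi_n(y/n)\big|\le
\begin{cases}C|y|^2/n,&|y|\le1,\\ C\min\{1,|y|/n\},&|y|>1.\end{cases}
\]
By scaling and dominated convergence, $\delta v(x,\cdot)-a(x)\xi(x)\psi_n\to0$ in $L^1(\kappa)$, uniformly in $x$. This gives the first two estimates.

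Next, $W_j=\{2^{-j-1}<n|y|\le2^j\}$, so $\int_{W_j}\psi_n\,d\kappa\to1$. As $u$ is smooth, $\sup_x\int_{W_j}|\delta u(x,y)|\,\kappa(dy)\to0$. Up to an error which tends to zero in $L^1(\kappa)$, uniformly in $x$, the function $\delta(u+v)(x,\cdot)$ therefore equals
\[
\delta u(x,\cdot)\one_{\R^d\setminus W_j}+a(x)\xi(x)\psi_n\one_{W_j}.
\]
The functional $g\mapsto\int(g+\theta e|g|)\,d\kappa$ is Lipschitz on $L^1(\kappa)$ and additive on functions with disjoint supports. Since $e=(-1)^j$ on $W_j$, the third estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:isaacs}]
Let $a_k$, $Y_k$ and $Z_k$ be as in Lemma~\ref{l:game}. Here $a_k$ is a continuous function of $(t_1,\dots,t_{k-1})$, and $Y_k,Z_k$ are continuous functions of $(t_1,\dots,t_k)$. For each $i\ge1$ choose $m_i$ so large that the open set
\[
U_i:=\Big\{t\in\T^{m_i}:\max_{k\le m_i}|Z_k(t)|>4^i\Big\}
\]
has measure greater than $1-2^{-i}$.

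Starting from $u_0=0$, we construct smooth functions $u_1,u_2,\dots$ in consecutive blocks. The $i$th block has $m_i$ steps, with frequencies $n_1,\dots,n_{m_i}$. Suppose that step $l$ of the whole construction is step $k$ of block $i$. We apply Lemma~\ref{l:step} to
\[
u=u_{l-1},\qquad a(x)=2^{-i}a_k(n_1x_1,\dots,n_{k-1}x_1),\qquad\eta=\eta_l\le2^{-l},
\]
with a large $j$ of the same parity as $k$. We then set $n_k:=2^{j^2+j}$ and $u_l:=u_{l-1}+v$. By Lemma~\ref{l:weyl}, we can take the ratios $n_k/n_{k-1}$ so large that
\begin{equation}\label{eq:event}
\big|\{x_1\in\T:(n_1x_1,\dots,n_{m_i}x_1)\in U_i\}\big|>1-2^{-i}.
\end{equation}

The tolerances $\eta_l$ are chosen as follows. The operators
\[
A_r\phi:=\int_{|y|>r}\delta\phi(\cdot,y)\,\kappa(dy)\qquad\text{and}\qquad A_r'\phi:=\frac{e^{rA}\phi-\phi}r
\]
are bounded in the supremum norm. For smooth periodic $\phi$, both converge uniformly to $A\phi$ as $r\to0$. Once $u_l$ is constructed, pick $r_l\le1/l$ such that $A_{r_l}u_l$ and $A_{r_l}'u_l$ are within distance $1$ of $Au_l$. For all later steps $l'>l$ we require that $\eta_{l'}(\|A_{r_l}\|+\|A_{r_l}'\|)\le2^{-l'}$. Then $u_l$ converges uniformly to a continuous periodic function $u$, and
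\begin{equation}\label{eq:compare}
\|A_{r_l}u-Au_l\|_\infty\le2,\qquad\|A_{r_l}'u-Au_l\|_\infty\le2.
\end{equation}

During the first $k$ steps of block $i$, the function $I_0u_l$ changes by $2^{-i}Y_k$ and $Au_l$ changes by $2^{-i}Z_k$. Both are evaluated at $(n_1x_1,\dots,n_kx_1)$, and the errors are at most the sum of the tolerances used. Since $|Y_k|<1$ and $\sum_l\eta_l\le1$, the sequence $Iu_l$ converges uniformly to a continuous periodic function $f$. By Theorem~\ref{t:cs}(i), $Iu=f$ in the viscosity sense.

On the set in \eqref{eq:event}, the values of $Au_l(x)$ vary by at least $2^i-1$ during block $i$. By the Borel--Cantelli lemma, $\limsup_l|Au_l(x)|=\infty$ for almost all $x$. The assertion now follows from \eqref{eq:compare}.
\end{proof}

\appendix
\section{Appendix}

The following form of Weyl's criterion is used in Sections~\ref{s:rough} and \ref{s:isaacs}.

\begin{lemma}\label{l:weyl}
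Fix $m$, and let $n_1,\dots,n_m$ be positive integers. As $\min_kn_{k+1}/n_k\to\infty$, the image of Lebesgue measure on $\T$ under $x\mapsto(n_1x,\dots,n_mx)$ converges weakly to Lebesgue measure on $\T^m$. In particular, the lower limit of the mass of an open set $U$ is at least $|U|$.
\end{lemma}

\begin{proof}
For fixed $z\in\Z^m\setminus\{0\}$ we have $\sum_kz_kn_k\ne0$ once all ratios are large. Every non-trivial Fourier coefficient of the image measure is therefore eventually zero.
\end{proof}

The next lemma is needed in the proof of Theorem~\ref{t:isaacs}.

\begin{lemma}\label{l:game}
Let $t_1,t_2,\dots$ be independent and uniformly distributed on $\T$, and let $\xi_k:=\cos2\pi t_k$. Put $c:=\theta/8$ and $\chi(z):=\min\{1,(1-2z)^+\}$. Starting from $Y_0=Z_0=0$, define
\begin{gather*}
a_k:=c(1-|Y_{k-1}|)\,\chi\big((-1)^kY_{k-1}\big),\\
Y_k:=Y_{k-1}+a_k\big(\xi_k+(-1)^k\theta|\xi_k|\big),\qquad Z_k:=Z_{k-1}+a_k\xi_k.
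\end{gather*}
Then $|Y_k|<1$ for all $k$ and all values of the $t_j$, and $\sup_k|Z_k|=\infty$ almost surely.
\end{lemma}

\begin{proof}
We have $|Y_k-Y_{k-1}|\le2a_k\le(1-|Y_{k-1}|)/4$, which gives the first assertion by induction.

As long as $Y\ge1/2$, the even steps leave $Y$ unchanged, and the odd steps multiply $1-Y$ by $1-c\xi_k+c\theta|\xi_k|$. Since
\[
\mathbb E\log\big(1-c\xi_k+c\theta|\xi_k|\big)\ge\frac{2c\theta}\pi-4c^2>0,
\]
the strong law of large numbers shows that $Y$ almost surely does not remain in $[1/2,1)$ from some time on. The same holds for $(-1,-1/2]$, by symmetry. The steps have size at most $1/4$, so $|Y_k|<1/2$ infinitely often, almost surely.

Suppose that $|Y_{k-1}|<1/2$ and $a_k<c/4$. Then $(-1)^kY_{k-1}>1/4$ and $|Y_k-Y_{k-1}|<1/16$, which forces $a_{k+1}\ge c/4$. Consequently $\sum_ka_k^2=\infty$ almost surely.

The process $Z$ is a martingale with increments bounded by $1$ and conditional variances $a_k^2/2$. Let $\tau:=\inf\{k:|Z_k|>r\}$. Optional stopping gives $\mathbb E\sum_{k\le\tau}a_k^2\le2(r+1)^2$. Hence $\tau<\infty$ almost surely, for every $r>0$.
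\end{proof}

\end{document}
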